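\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\liez}{\mathfrak{z}}
\newcommand{\liea}{\mathfrak{a}}
\newcommand{\liep}{\mathfrak{p}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Four-step nilpotent Lie groups without affine structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every connected and simply connected nilpotent Lie group of class at most $3$ acts simply transitively on a vector space by affine transformations. We prove that the bound $3$ is sharp. In every sufficiently large dimension there is a nilpotent Lie group of class $4$ which carries no left-invariant affine structure.

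These groups are metabelian, so Milnor's question also has a negative answer for two-step solvable groups. The proof takes place on the Lie algebra level and uses only linear algebra and dimension counts.

As applications we obtain metabelian groups of class $4$ of two kinds: finitely generated torsion-free groups with no affine crystallographic action, and finite $p$-groups which are not multiplicative groups of left braces.
\end{abstract}

\maketitle

\section{Milnor's question for groups of small class}

A question raised by J.~Milnor in 1977 \cite{Mi} is whether each connected and simply connected solvable Lie group can be realized as a simply transitive subgroup of $\Aff(\R^n)$. For nilpotent groups of class at most $3$, such a realization had already been constructed by J.~Scheuneman \cite{Sch1}.

The first counterexample is due to Y.~Benoist \cite{Be}. Others were found by D.~Burde and F.~Grunewald \cite{BG} and by Burde \cite{Bu1}; see also \cite{Bu3}. These groups are filiform of dimension at least $10$, so their class is at least $9$.

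This leaves the problem of finding the class at which the answer changes. K.~Dekimpe and M.~Hartl \cite{DH} studied class $4$ and obtained positive results under additional hypotheses. In the other direction, Burde and Dekimpe \cite{BD} found a metabelian nilpotent Lie algebra without a Novikov structure, which is an affine structure of a special kind. To our knowledge, Milnor's question has remained open both for groups of class $4$ and for metabelian groups. A survey is given in \cite{Bu2}. In this paper we settle both cases.

\begin{theorem}\label{main}
For every sufficiently large $n$ there is a connected and simply connected nilpotent Lie group $G$ of dimension $n$ with the following properties.
\begin{enumerate}
\item $G$ is metabelian of class $4$, and its Lie algebra is defined over $\Q$.
\item $G$ has no left-invariant affine structure. In particular, it does not act simply transitively on $\R^n$ by affine transformations.
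\end{enumerate}
\end{theorem}

Neither the class nor the derived length can be lowered.

Our starting point is the description of simply transitive actions given by Burde, Dekimpe and Deschamps \cite{BDD}, which extends the classical one for $\Aff(\R^n)$. Such an action of a nilpotent group is unipotent, and it amounts to a Lie algebra homomorphism with bijective translational part and nilpotent linear part. We recall this in the next section. Bijectivity says that the space acted upon is no larger than the Lie algebra. We exploit this by building a Lie algebra in which almost every dimension is forced to play a prescribed role.

The construction, given in Section~\ref{constr}, has three ingredients. The first is a large generic central extension. In Section~\ref{centre} we show that it confines the products $x\cdot y$ to a space only slightly larger than the commutator ideal. The second is a system of brackets of class $3$. In Section~\ref{rigid} we show that it forces $x\cdot y=\frac23[x,y]$ for all $y$ in a certain subspace $Y$. The third consists of brackets of class $4$, which express some elements of $Y$ as commutators of length three. For these the natural coefficient would be $\frac34$, and Section~\ref{obstr} turns the discrepancy into a contradiction. In the last section we pass to lattices and finite groups.

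\section{From affine actions to left-symmetric products}

\begin{definition}
A left-symmetric structure on a Lie algebra $\lieg$ is a bilinear product $(x,y)\mapsto x\cdot y=L(x)y$ such that
\[ x\cdot y-y\cdot x=[x,y],\qquad [L(x),L(y)]=L([x,y])\qquad(x,y\in\lieg). \]
\end{definition}

A left-invariant affine structure on a Lie group is a flat, torsion-free, left-invariant connection $\nabla$. It gives a left-symmetric structure by $x\cdot y=\nabla_xy$. Equivalently, one has a $\lieg$-module $M$ and a bijective $1$-cocycle $c:\lieg\to M$, the product being $x\cdot y=c^{-1}(x\,c(y))$.

The link with actions is the case $N=\R^n$ of \cite[Theorem 3.1]{BDD}. In this case the unipotence goes back to \cite{Sch2}.

\begin{theorem}[\cite{BDD}]\label{bdd}
Let $G$ be a connected and simply connected nilpotent Lie group with Lie algebra $\lieg$. A representation $\rho:G\to\Aff(\R^n)$ is simply transitive if and only if the translational part of $d\rho$ is a bijection $\lieg\to\R^n$ and the linear part of every $d\rho(x)$ is nilpotent.
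\end{theorem}

Thus a simply transitive action yields a left-symmetric structure in which every $L(x)$ is nilpotent. A standard weight space argument shows that it is enough to exclude structures of this kind.

\begin{lemma}\label{nilp}
If a complex nilpotent Lie algebra $\lieg$ has a left-symmetric structure, then it has one in which every $L(x)$ is nilpotent.
\end{lemma}

\begin{proof}
Let $c:\lieg\to M$ be a bijective cocycle, and decompose $M$ into generalized weight spaces $M_\chi$. For a weight $\chi\neq0$ we have $H^1(\lieg,M_\chi)=0$, so the corresponding component of $c$ is $x\mapsto xv$ for some $v\in M_\chi$. The operators $n(x)=x-\chi(x)$ on $M_\chi$ form a representation by nilpotent maps. By Engel's theorem, $M'=n(\lieg)M_\chi$ is a proper subspace.

Replace $M_\chi$ by $M'\oplus\C$, with action $n\oplus0$ and cocycle $x\mapsto(n(x)v,\chi(x))$. The value of this cocycle determines $xv$. Doing this for all $\chi\ne0$, we obtain an injective cocycle into a module of dimension at most $\dim\lieg$, on which $\lieg$ acts by nilpotent maps. This cocycle is bijective.
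\end{proof}

\section{A family of metabelian Lie algebras}\label{constr}

In this section we define the Lie algebras. We work over $\C$, but all spaces and maps in the construction are defined over $\Q$. There are three integer parameters, chosen in this order: $m$ is a large absolute constant, $t$ is large in terms of $m$, and $D$ is large in terms of $m$ and $t$.

\subsection*{The underlying spaces}
In the polynomial ring $\C[\tau,a_1,a_2,b_1,b_2]$ consider the subspaces
\[ W=\langle\tau^ia_1,\tau^ia_2:0\le i<m\rangle,\qquad U=\langle\tau^ib_1,\tau^ib_2:0\le i<m\rangle, \]
\[ Q=WU,\qquad Z_0=W^2Q\oplus U^2Q. \]
Products of polynomials are written without a dot. We have $\dim W=\dim U=2m$ and $\dim Q=8m-4$.

Put $Z=Z_0\oplus\C^{9m}$. Let $(z_i)_{i\in P}$ be the family of all vectors $\beta+\nu$, where $\beta$ is a monomial in $Z_0$ and $\nu\in\{0,1,2,3\}^{9m}$. No two of them are proportional. We call the elements of $P$ \emph{points}, and a point is \emph{basic} if $\nu=0$.

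A \emph{line} is a set of four points obtained by varying one coordinate of $\nu$. Two distinct points lie on at most one line, and a line contains at most one basic point. For $i,j$ on a line, let $d_{ij}$ be the varying coordinate of $j$ minus that of $i$. Then $d_{ij}\neq0$ for $i\ne j$, and any points $i,j,h$ of the line satisfy
\begin{equation}\label{collinear}
d_{jh}z_i+d_{hi}z_j+d_{ij}z_h=0.
\end{equation}

For each point $i$ take a vector space $R_i$ of dimension $t$, written as $R_i=R_i^0\oplus W\oplus U$ if $i$ is basic and as $R_i=R_i^0$ otherwise. Let $Y_i=R_i^*$ and $Y=\bigoplus_iY_i$. Let $E_i$ be the space of symmetric bilinear forms on $R_i$. Finally, take a space $\liez\supset Z$ of dimension $D$, and a space $F$ such that
\[ X=W\oplus U\oplus\bigoplus_{i\in P}(R_i^0\oplus E_i)\oplus F \]
has a prescribed dimension between $10D$ and $10D+10$. We set
\[ \lieg=X\oplus Q\oplus Y\oplus\liez. \]
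For fixed $m$ and $t$, every sufficiently large integer occurs as $\dim\lieg$. The codimension $n_0$ of $F\oplus\liez$ in $\lieg$ does not depend on $D$.

We write $x_W$, $x_U$ and $e_i(x)$ for the components of $x\in\lieg$ in $W$, $U$ and $E_i$. We regard $R_i$ as a subspace of $X$, and denote by $\pi_i:\lieg\to R_i$ the projection along the other summands.

\subsection*{Generic tensors}
For each line $\kappa$ we need a symmetric trilinear form $T_\kappa$ on $R_\kappa=\bigoplus_{i\in\kappa}R_i$. Put $r=\lceil3\sqrt t\,\rceil$.

\begin{lemma}\label{genT}
There is a rational form $T=T_\kappa$ with the following properties, for all distinct $i,j,h\in\kappa$.
\begin{itemize}
\item[(T1)] For $0\neq\eta\in R_\kappa$, the form $T(\,\cdot\,,\,\cdot\,,\eta)$ on $R_i^0\times R_j^0$ has rank greater than $t/2$.
\item[(T2)] Suppose that each of the families $x_1,\dots,x_r,x_1',\dots,x_r'\in R_i$ and $y_1,\dots,y_r\in R_j$ and $v_1,\dots,v_r\in R_h$ is linearly independent. Let $y_b'\in R_j$ and $v_c'\in R_h$ be arbitrary. Then the numbers
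\[ T(x_a',y_b,v_c)+T(x_a,y_b',v_c)+T(x_a,y_b,v_c')\qquad(1\le a,b,c\le r) \]
are not all zero.
\end{itemize}
\end{lemma}

\begin{proof}
For fixed $\eta\neq0$, the map sending $T$ to the bilinear form in (T1) is surjective, because multiplication by $\eta$ is injective in the symmetric algebra of $R_\kappa$. Bilinear forms of rank at most $t/2$ have codimension at least $(t/2-4m)^2$. This exceeds the number $4t$ of parameters for $\eta$.

For fixed vectors, the vanishing of the numbers in (T2) imposes $r^3$ linear conditions on $T$. They are independent, as one sees by reducing the corresponding tensors modulo $\langle x_1,\dots,x_r\rangle\otimes R_j\otimes R_h$. The vectors depend on $6rt<r^3$ parameters.

So the unsuitable forms lie in a proper Zariski closed set, and its complement contains a rational point.
\end{proof}

We also need an alternating map $\omega:X\times X\to\liez$. The following count of isotropic subspaces is of a familiar type; compare \cite{BGH}.

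\begin{lemma}\label{genO}
There is a rational $\omega$ with the following properties, for every subspace $X'\subset X$ of dimension $k$.
\begin{itemize}
\item[($\Omega$1)] If $\omega(X',X')$ does not span $\liez$, then $k\le6.8D$.
\item[($\Omega$2)] If the span of $\omega(X',X')$ in $\liez$, or its span in $\liez/Z$, has dimension $j$ and codimension at least $D/2$, then $\binom k2\le j+21k$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $e=\dim X$. Fix $X'$ and a subspace of $\liez$, or of $\liez/Z$, of dimension $j$ and codimension $a>0$. Requiring $\omega(X',X')$ to lie in this subspace imposes $a\binom k2$ independent linear conditions. The two subspaces depend on $k(e-k)+aj$ parameters. So for $\omega$ outside a proper Zariski closed set, such an inclusion implies
\[ \binom k2\le j+\frac{k(e-k)}a. \]
For $a\geq D/2$ this gives ($\Omega$2). For any $a\ge1$ it gives $k\bigl(\frac{3k-1}2-e\bigr)\le D$, which fails for $k>6.8D$ and large $D$.
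\end{proof}

\subsection*{The bracket}
We let $\liez$ be central and $Q\oplus Y\oplus\liez$ be abelian. For $x\in X$ and $y\in Y_i$ put
\[ [x,y]=y(\pi_ix)\,z_i. \]
For $x\in X$ and $q\in Q$, consider the linear map $W\oplus U\to Z_0$ given by $w+u\mapsto(wx_W+ux_U)q$. The vectors $z_i$ with $i$ basic form a basis of $Z_0$. The coordinates of our map in this basis, extended by zero on $R_i^0$, are elements of the spaces $Y_i$. We define $[x,q]\in Y$ to be their sum. Thus
\begin{equation}\label{xxq}
[x',[x,q]]=(x'_Wx_W+x'_Ux_U)\,q.
\end{equation}
For $x,x'\in X$ put
\[ [x,x']=(x_Wx'_U-x'_Wx_U)+\sum_{i\in P}\varphi_i(x,x')+\sum_\kappa\varphi_\kappa(x,x')+\omega(x,x'), \]
where
\begin{align*}
\varphi_i(x,x')&=e_i(x')(\pi_ix,\,\cdot\,)-e_i(x)(\pi_ix',\,\cdot\,)\in Y_i,\\
\varphi_\kappa(x,x')&=\sum_{i,j\in\kappa}d_{ij}\,T_\kappa(\pi_ix,\pi_jx',\,\cdot\,)\in\bigoplus_{h\in\kappa}Y_h.
\end{align*}
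In particular, for $w,w'\in W$, $u,u'\in U$, $x\in\lieg$ and $e\in E_i$, we have modulo $\liez$
\begin{equation}\label{special}
[w,w']\equiv[u,u']\equiv0,\qquad[w,u]\equiv wu,\qquad[x,e]\equiv e(\pi_ix,\,\cdot\,),\qquad[x,F]\equiv0.
\end{equation}

\begin{proposition}\label{lie}
This bracket makes $\lieg$ a metabelian nilpotent Lie algebra of class $4$, with $[\lieg,\lieg]=Q\oplus Y\oplus\liez$. Moreover, there are sets $S_0\subset S\subset X$ such that, modulo $\liez$, the space $Q$ lies in the span of $[S_0,S_0]$ and $Q+Y$ lies in the span of $[S,S]$. They satisfy $|S_0|=O(\sqrt m)$ with an absolute constant, and $|S|=O(\sqrt t)$ with a constant depending only on $m$.
\end{proposition}

\begin{proof}
The Jacobi identity holds for $x,x'\in X$ and $q\in Q$, because \eqref{xxq} is symmetric in $x,x'$. The only other case to check is that of three elements $x,x',x''\in X$. The $Q$-components of the inner brackets contribute nothing, since
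\[ \sum_{\rm cyc}x_W(x'_Wx''_U-x''_Wx'_U)=0=\sum_{\rm cyc}x_U(x'_Wx''_U-x''_Wx'_U). \]
The contribution of $\varphi_i$ vanishes because the forms in $E_i$ are symmetric. That of $\varphi_\kappa$ is
\[ \sum_{i,j,h\in\kappa}T_\kappa(\pi_ix,\pi_jx',\pi_hx'')(d_{jh}z_i+d_{hi}z_j+d_{ij}z_h)=0. \]

Let $A_0$ consist of the integers in $[0,m-1]$ which are smaller than, or divisible by, $\lceil\sqrt m\,\rceil$. Put $A=A_0\cup(m-1-A_0)$. Then $A+A=\{0,\dots,2m-2\}$, and we let $S_0$ consist of the monomials in $W$ and $U$ whose $\tau$-exponent lies in $A$.

For each point $i$ take a basis $\rho_1,\dots,\rho_t$ of $R_i$ with $\rho_1,\dots,\rho_r\in R_i^0$. We obtain $S$ by adding to $S_0$, for each $i$, these $r$ vectors and the $r$ forms
\[ \sum_{a=1}^r(\rho_a^*\otimes\rho_{br+a}^*+\rho_{br+a}^*\otimes\rho_a^*)\in E_i\qquad(0\le b<r), \]
where $\rho_c^*=0$ for $c>t$. By \eqref{special} both sets are as required.

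By ($\Omega$1), $[F,F]$ spans $\liez$. Hence $[\lieg,\lieg]=Q\oplus Y\oplus\liez$, which is abelian. The next two terms of the lower central series lie in $Y\oplus Z$ and in $Z$. Finally $[w,[w,[w,u]]]=w^3u$, so the class is exactly $4$.
\end{proof}

\section{The central subspace acts by translations}\label{centre}

From now until the end of Section~\ref{obstr}, we suppose that $\lieg$ has a left-symmetric structure in which every $L(x)$ is nilpotent. Let $\liep$ be the span of all products. It contains $[\lieg,\lieg]$, so
\[ \liep=X_0\oplus Q\oplus Y\oplus\liez,\qquad\text{where }X_0=X\cap\liep. \]
Unless stated otherwise, implied constants depend only on $m$. Our goal in this section is the following.

\begin{theorem}\label{transl}
We have $\lieg\cdot\liez=\liez\cdot\lieg=0$ and $\dim X_0=O(t^{3/4})$.
\end{theorem}

We will use one computation twice. Let $\theta$ be a linear map of $\lieg$ which commutes with $L(x)$, $L(x')$, $L(\theta x)$ and $L(\theta x')$. Then
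\[ (\theta x)\cdot(\theta x')=\theta\bigl((\theta x)\cdot x'\bigr)=\theta[\theta x,x']+\theta^2(x'\cdot x), \]
and therefore
\begin{equation}\label{nij}
[\theta x,\theta x']=\theta\bigl([\theta x,x']+[x,\theta x']\bigr)-\theta^2[x,x'].
\end{equation}

\begin{lemma}\label{inert}
We have $\lieg\cdot\liez=\liez\cdot\lieg=0$.
\end{lemma}

\begin{proof}
The two products agree since $\liez$ is central. Suppose that $g\cdot\liez\neq0$. As $L(g)$ is nilpotent, some positive power $\theta$ of it satisfies $\theta\liez\neq0$ and $\theta^2\liez=0$. Put
\[ F_1=\{x\in F:[g,x]=0\},\qquad F_2=\{x\in F_1:\theta x\in F_1\}. \]
Then $\theta$ commutes with $L(F_1)$. Since $[g,F]\subset\liez$, the space $F_1$ has codimension at most $D$ in $F$, and at most $2D+n_0$ in $\lieg$. Hence $\dim F_2\ge7D-2n_0$.

For $x,x'\in F_2\cap\ker\theta$ we have $\theta\omega(x,x')=x\cdot\theta x'-x'\cdot\theta x=0$. So $\dim(F_2\cap\ker\theta)\le6.8D$ by ($\Omega$1), and $k=\dim\theta F_2$ is at least $D/5-2n_0$.

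By \eqref{nij}, $\omega(\theta F_2,\theta F_2)$ lies in $\liez\cap\theta\liez$. This space is contained in both the kernel and the image of $\theta|_\liez$, so its dimension is at most $D/2$. Now ($\Omega$2) gives $\binom k2\le D/2+21k$, which is false for large $D$.
\end{proof}

In particular, $L(x)$ and $L(x')$ commute whenever $[x,x']\in\liez$. Consider the ideal $\liea=Q\oplus Y\oplus Z$ of $\lieg$, and put $I=\liea+\liea\cdot\lieg$.

\begin{lemma}\label{iso}
We have $\omega(X_0,X_0)\subset I$, and $\dim I$ is bounded independently of $D$.
\end{lemma}

\begin{proof}
Let $V=\C v\oplus\lieg$ be the $\lieg$-module given by $xv=x$ and $xu=x\cdot u$ for $u\in\lieg$. Then $I=\liea V$ is a submodule. On $V/I$, each commutator acts like an element of $\liez$, and $\lieg\liez V=\liez\lieg V=0$. So the action on $V/I$ of a product of three or more elements of $\lieg$ does not depend on their order.

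Let $x,x'\in X_0$. Then $xv=pv$ and $x'v=p'v$, where $p$ and $p'$ are sums of products of two elements. In $V/I$ we find
\[ xx'v=xp'v=p'xv=p'pv=pp'v=px'v=x'pv=x'xv. \]
Thus $[x,x']\in I$, and so $\omega(x,x')\in I$.

For the second assertion let $s\in S$, $\theta=L(s)$ and $F_s=\{x\in F:\theta x\in F\oplus\liez\}$. This subspace has codimension at most $n_0$ in $F$. By \eqref{nij} and Lemma~\ref{inert}, $[\theta F_s,\theta F_s]=0$. So by ($\Omega$2) the projection of $\theta F_s$ to $F$ has dimension at most $43$. It follows that $s\cdot\lieg$ has dimension at most $2n_0+43$ modulo $\liez$. Proposition~\ref{lie} gives $\liea\cdot\lieg\subset S\cdot(S\cdot\lieg)$, whence
\[ \dim I\le\dim\liea+|S|^2(2n_0+43).\qedhere \]
\end{proof}

We take $D$ large enough to ensure $\dim I\le D/2$. As $Z\subset I$, property ($\Omega$2) then applies to $X_0$ both in $\liez$ and in $\liez/Z$.

\begin{proof}[Proof of Theorem~\ref{transl}]
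It remains to bound $k=\dim X_0$. We have $\liea\cdot\lieg\subset S\cdot\liep$ and $\dim(\liep/\liez)=O(t)+k$. Hence $\dim I=O(\sqrt t\,(t+k))$. By ($\Omega$2), $k^2=O(\sqrt t\,(t+k))$, and so $k=O(t^{3/4})$.
\end{proof}

\section{Products with $Y$ are multiples of the bracket}\label{rigid}

We now use the brackets $\varphi_i$ and $\varphi_\kappa$ to determine one part of the product completely.

\begin{theorem}\label{twothirds}
We have $\dim X_0<m$. For all $x\in\lieg$ and $y\in Y$,
\[ x\cdot y=\tfrac23[x,y],\qquad y\cdot x=-\tfrac13[x,y]. \]
\end{theorem}

We call a dimension, codimension or rank \emph{small} if it is $O(t^{3/4})$. The following lemma is a form of Amitsur's lemma on locally linearly dependent operators; see \cite{BS}.

\begin{lemma}\label{amitsur}
Let $\sigma_1,\dots,\sigma_d:A\to B$ be linear maps such that every non-trivial linear combination has rank at least $dr$. Then there are $u_1,\dots,u_r\in A$ for which the $dr$ vectors $\sigma_a(u_b)$ are linearly independent.
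\end{lemma}

\begin{proof}
Choose $u_1$ such that the span $B_1$ of the vectors $\sigma_a(u_1)$ has maximal dimension. Suppose that a non-trivial combination $\sigma$ kills $u_1$. Then $\sigma(A)\subset B_1$, for if $\sigma(u)\notin B_1$, then $u_1+\epsilon u$ gives a larger span for small $\epsilon\ne0$. So $\rank\sigma<d$, a contradiction. Hence $\dim B_1=d$. Now pass to $B/B_1$ and use induction on $r$.
\end{proof}

Our main tool is a space of relations. Let $H$ be $Z$ or $Z\oplus\C$, and let $\lambda:\lieg\to H$ be a linear map which is the identity on $Z$. Identify $H^*\otimes\lieg$ with $\Hom(H,\lieg)$, and put
\[ \Sigma=\Bigl\{\sum_a\ell_a\otimes x_a\ :\ \sum_a\ell_a\bigl(\lambda(x_a\cdot p)\bigr)=0\text{ for all }p\in\liep\Bigr\}. \]
By Lemma~\ref{inert},
\begin{equation}\label{room}
\codim\Sigma\le\dim(\liep/\liez)=t|P|+\dim Q+\dim X_0.
\end{equation}

\begin{lemma}\label{oneblock}
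For each point $i$ there is a non-zero subspace $H_i\subset H$ such that the image of $\Sigma$ in $\Hom(H_i,R_i)$, under $s\mapsto\pi_i\circ s|_{H_i}$, has small dimension.
\end{lemma}

\begin{proof}
For $\ell\in H^*$ define $\sigma_\ell:\lieg\to R_i$ by requiring $y(\sigma_\ell u)=\ell(\lambda(y\cdot u))$ for all $y\in Y_i$. The space $E'=\{e\in E_i:\lambda(e\cdot\liep)=0\}$ has codimension $O(t)$ in $E_i$. Let $s=\sum\ell_a\otimes x_a\in\Sigma$, $e\in E'$ and $u\in\lieg$. From \eqref{special} and the identity $[x,e]\cdot u=x\cdot(e\cdot u)-e\cdot(x\cdot u)$ we get
\[ \sum_ae(\pi_ix_a,\sigma_{\ell_a}u)=0. \]
So all the elements
\begin{equation}\label{sym}
\sum_a(\sigma_{\ell_a}u)(\pi_ix_a)\in S^2R_i\qquad(s\in\Sigma,\ u\in\lieg)
\end{equation}
lie in one subspace of dimension $O(t)$.

For a subspace $J\subset R_i$ put $\Lambda(J)=\{\ell:\sigma_\ell(\lieg)\subset J\}$. Choose $J$ maximizing $\dim\Lambda(J)-t^{-3/4}\dim J$. Then $\dim J$ is small, and $\sigma_\ell$ has rank at least $t^{3/4}$ modulo $J$ for every $\ell\notin\Lambda(J)$.

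Suppose first that $\Lambda(J)=H^*$. If $y\in Y_i$ vanishes on $J$, then $\lambda(y\cdot\lieg)=0$, and so $\lambda(x\cdot y)=y(\pi_ix)z_i$. As $y\in\liep$, it follows that $\pi_is(z_i)\in J$ for all $s\in\Sigma$. We can take $H_i=\C z_i$.

Otherwise let $H_i$ be the annihilator of $\Lambda(J)$, and let $\ell_1,\dots,\ell_d$ be a basis of a complement of $\Lambda(J)$. Put $\bar R=R_i/J$. Write $s\equiv\sum_{a=1}^d\ell_a\otimes x_a$ modulo $\Lambda(J)\otimes\lieg$, and let $\bar\Sigma\subset\bar R^d$ be the image of $\Sigma$ under $s\mapsto(\pi_ix_a+J)_a$. It suffices to show that $\dim\bar\Sigma$ is small.

By Lemma~\ref{amitsur} there are $u_1,\dots,u_r$ such that the vectors $\sigma_{\ell_a}u_b$ are independent in $\bar R$. The map
\[ \bar R^{dr}\to S^2\bar R,\qquad(\rho_{ab})\mapsto\sum_{a,b}(\sigma_{\ell_a}u_b)\rho_{ab} \]
then has a kernel of dimension $\binom{dr}2=O(t)$. By \eqref{sym} it sends $\bar\Sigma^r$ into a space of dimension $O(t)$. Hence $\dim\bar\Sigma=O(t/r)=O(\sqrt t)$.
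\end{proof}

Together, these constraints use up almost all the codimension allowed by \eqref{room}.

\begin{proposition}\label{blocks}
For each point $i$ we have $Y_i\cdot\lieg\subset\C z_i$ and $\lieg\cdot Y_i\subset\C z_i$. Moreover, for any $\lambda$ as above, the space
\[ R_i'=\{x\in R_i^0:\lambda(x\cdot\liep)\subset\C z_i\} \]
has small codimension in $R_i^0$.
\end{proposition}

\begin{proof}
Combine the maps of Lemma~\ref{oneblock} into
\[ \Pi:\Hom(H,\lieg)\to\bigoplus_i\Hom(H_i,R_i). \]
Its image contains $\bigoplus_i\Hom(H_i,R_i^0)$, so
\[ (t-4m)\sum_i\dim H_i\le\rank\Pi\le\codim(\Sigma\cap\ker\Pi)\le t|P|+O(t^{3/4}). \]
Here the last inequality follows from \eqref{room}, Theorem~\ref{transl} and Lemma~\ref{oneblock}. Therefore each $H_i$ is one-dimensional, and $\Sigma\cap\ker\Pi$ has small codimension in $\ker\Pi$.

The kernel of $\Pi$ contains $H_i^\perp\otimes R_i^0$ and $H^*\otimes E_i$. Consequently
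\[ R'=\{x\in R_i^0:\lambda(x\cdot\liep)\subset H_i\}\quad\text{and}\quad E'=\{e\in E_i:\lambda(e\cdot\liep)=0\} \]
have small codimension in $R_i^0$ and $E_i$. For $x\in R'$ and $e\in E'$ we have $\lambda([x,e]\cdot\lieg)\subset H_i$.

These brackets span $Y_i$ modulo $\liez$. Otherwise there would be $0\neq\eta\in R_i$ with $\eta R'\subset S^2R_i$ contained in the annihilator of $E'$, which is impossible by dimension. Hence $\lambda(Y_i\cdot\lieg)\subset H_i$. Choose $x\in R'$ and $y\in Y_i$ with $y(x)=1$. Then $z_i=\lambda(x\cdot y-y\cdot x)\in H_i$, so $H_i=\C z_i$ and $R'=R_i'$.

For $H=Z\oplus\C$, the last component of $\lambda$ can be any functional vanishing on $Z$. Thus $Y_i\cdot\lieg\subset Z$, and so $Y_i\cdot\lieg\subset\C z_i$. Since $[\lieg,Y_i]\subset\C z_i$, the same holds for $\lieg\cdot Y_i$.
\end{proof}

We can now improve the estimate of Theorem~\ref{transl}. This is the step which determines $m$.

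\begin{lemma}\label{slack}
If $m$ is large enough, then $\dim X_0<m$.
\end{lemma}

\begin{proof}
Let $k=\dim X_0$. By Propositions~\ref{lie} and~\ref{blocks},
\[ I\subset Y+Z+Q+S_0\cdot\liep\subset Y+Z+Q+S_0\cdot(X_0+Q). \]
By Lemma~\ref{iso}, the span of $\omega(X_0,X_0)$ in $\liez/Z$ therefore has dimension at most $8m+|S_0|(8m+k)$. Now ($\Omega$2) gives $k^2=O(\sqrt m\,(m+k))$, so $k=O(m^{3/4})$. The constants here are absolute.
\end{proof}

For the rest of this section let $H=Z$, and fix a projection $\lambda:\lieg\to Z$. By Proposition~\ref{blocks} there are linear maps $\Delta_i:\lieg\to R_i$ such that
\begin{equation}\label{delta}
y\cdot x=-y(\Delta_ix)\,z_i,\qquad x\cdot y=y(\pi_ix-\Delta_ix)\,z_i\qquad(y\in Y_i,\ x\in\lieg).
\end{equation}
We have to show that $\Delta_i=\frac13\pi_i$. If $x\in R_i'$ and $h\neq i$, then $x\cdot Y_h\subset\C z_i\cap\C z_h=0$. So $\Delta_hx=\pi_hx=0$ for such $x$ and $h$.

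\begin{lemma}\label{triple}
Let $i\neq j$ be points of a line $\kappa$, and write $T=T_\kappa$. For $x\in R_i'$, $x'\in R_j'$ and $u\in\lieg$,
\begin{multline*}
\lambda\bigl(u\cdot(x\cdot x')\bigr)=\sum_{h\in\kappa}d_{jh}\bigl(T(x,x',\Delta_hu)-T(x-\Delta_ix,x',\pi_hu)\bigr)z_i\\
-\sum_{h\in\kappa}d_{hi}\,T(x,\Delta_jx',\pi_hu)\,z_j.
\end{multline*}
\end{lemma}

\begin{proof}
We evaluate the three terms on the right of
\[ u\cdot(x\cdot x')=x\cdot(x'\cdot u)+x\cdot[u,x']+[u,x]\cdot x'. \]
We have $[x,x']\equiv d_{ij}T(x,x',\,\cdot\,)$ modulo $\liez$. So \eqref{delta} and \eqref{collinear} give
\[ x\cdot(x'\cdot u)-x'\cdot(x\cdot u)=\sum_{h\in\kappa}T(x,x',\Delta_hu)(d_{jh}z_i+d_{hi}z_j). \]
The map $\lambda$ sends the two terms on the left into $\C z_i$ and $\C z_j$ respectively. Hence
\[ \lambda\bigl(x\cdot(x'\cdot u)\bigr)=\sum_hd_{jh}T(x,x',\Delta_hu)\,z_i. \]

The brackets $[u,x']$ and $[u,x]$ lie in $Y\oplus\liez$. Only the $Y_i$-component of the first and the $Y_j$-component of the second contribute to the remaining terms. Since $\kappa$ is the only line through $i$ and $j$, these components are
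\[ \sum_hd_{hj}T(\pi_hu,x',\,\cdot\,)|_{R_i}\quad\text{and}\quad\sum_hd_{hi}T(\pi_hu,x,\,\cdot\,)|_{R_j}. \]
The formula now follows from \eqref{delta}.
\end{proof}

\begin{lemma}\label{third}
The space $R_i''=\{x\in R_i':\Delta_ix=\frac13x\}$ has small codimension in $R_i^0$.
\end{lemma}

\begin{proof}
Let $i,j,h$ be distinct points of a line, and apply Lemma~\ref{triple} with $u=x''\in R_h'$. The left side lies in $\C z_h=\C(d_{jh}z_i+d_{hi}z_j)$. Comparing coefficients, we find
\begin{equation}\label{deriv}
T(\Delta_ix,x',x'')+T(x,\Delta_jx',x'')+T(x,x',\Delta_hx'')=T(x,x',x'')
\end{equation}
on $R_i'\times R_j'\times R_h'$.

Suppose that $x\mapsto\Delta_ix-\delta x$ has rank at least $2r$ on $R_i'$ for every $\delta\in\C$. Then Lemma~\ref{amitsur} gives $x_1,\dots,x_r\in R_i'$ such that the vectors $x_a$ and $\Delta_ix_a$ are independent. Take independent $y_b\in R_j'$ and independent $v_c\in R_h'$, and put $x'_a=\Delta_ix_a$, $y_b'=\Delta_jy_b-y_b$ and $v_c'=\Delta_hv_c$. Then \eqref{deriv} contradicts (T2).

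So for every point $i$, the map $\Delta_i$ is a scalar $\delta_i$ on a subspace of $R_i'$ of codimension less than $2r$. By (T1), $T$ does not vanish on the product of three such subspaces. Thus \eqref{deriv} gives $\delta_i+\delta_j+\delta_h=1$. This holds for any three of the four points of a line, so each $\delta_i$ equals $\frac13$.
\end{proof}

It remains to remove the small error. This is possible because each point lies on more lines than the dimension of $Q\oplus X_0$.

\begin{proof}[Proof of Theorem~\ref{twothirds}]
The first assertion is Lemma~\ref{slack}. Put $\varepsilon_h=\Delta_h-\frac13\pi_h$. Let $i\ne j$ lie on $\kappa$, and let $x\in R_i''$ and $x'\in R_j''$. By \eqref{collinear}, the formula of Lemma~\ref{triple} becomes
\[ \lambda\bigl(u\cdot(x\cdot x')\bigr)=\sum_{h\in\kappa}\Bigl(d_{jh}T(x,x',\varepsilon_hu)\,z_i+\tfrac13d_{ij}T(x,x',\pi_hu)\,z_h\Bigr). \]
Let $s\in\Sigma$. As $x\cdot x'\in\liep$, we get $T(x,x',\eta)=0$ for all such $x,x'$, where
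\[ \eta=\sum_{h\in\kappa}\Bigl(d_{jh}\,\varepsilon_hs(z_i)+\tfrac13d_{ij}\,\pi_hs(z_h)\Bigr)\in R_\kappa. \]
By (T1) and Lemma~\ref{third}, $\eta=0$. The summand with index $h$ lies in $R_h$, so each summand vanishes. Taking $j=h$ gives $\pi_hs(z_h)=0$. Taking $j\neq h$ then gives $\varepsilon_hs(z_i)=0$ for all $i\in\kappa$. As $\kappa$ runs through the lines containing $h$, the differences $z_i-z_h$ span the summand $\C^{9m}$ of $Z$. So $\varepsilon_hs(\C^{9m})=0$.

Suppose that some $\varepsilon_h$ has a non-zero coordinate $\xi\in\lieg^*$. We have shown that the annihilator of $\Sigma$ in $Z\otimes\lieg^*$ contains the spaces
\[ \C^{9m}\otimes\xi\qquad\text{and}\qquad z_i\otimes\pi_i^*Y_i\quad(i\in P). \]
Their sum is direct. Indeed, suppose $\zeta\otimes\xi=\sum_iz_i\otimes\pi_i^*y_i$ with $\zeta\in\C^{9m}$. Since $z_i\notin\C^{9m}$, restriction to $R_i^0$ shows that $y_i=0$ for every non-basic $i$. The remaining $z_i$ form a basis of $Z_0$, so $\zeta=0$ and all $y_i=0$.

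Hence $\codim\Sigma\ge t|P|+9m$. This contradicts \eqref{room}, as $\dim Q+\dim X_0<9m$. So all $\varepsilon_h$ vanish, and \eqref{delta} gives the result.
\end{proof}

\section{The obstruction in class four}\label{obstr}

We now turn to the subspaces $W$, $U$ and $Q$, and show that no product can have all the properties found so far.

\begin{theorem}\label{nolsa}
The complex Lie algebra $\lieg$ has no left-symmetric structure.
\end{theorem}

By Lemma~\ref{nilp} it suffices to contradict the standing assumption of Section~\ref{centre}. Put $K=Y\oplus\liez$. Theorems~\ref{transl} and~\ref{twothirds} give
\begin{equation}\label{K}
\lieg\cdot(\lieg\cdot K)=0,\qquad Q\cdot K=0.
\end{equation}
For $w,w'\in W$ and $q\in Q$, Theorem~\ref{twothirds} and \eqref{xxq} give
\begin{align}
w\cdot(q\cdot w')&=[w,q]\cdot w'+q\cdot(w\cdot w')=-\tfrac13ww'q+q\cdot(w\cdot w'),\label{wqw}\\
w\cdot(w'\cdot q)&=w\cdot[w',q]+w\cdot(q\cdot w')=\tfrac13ww'q+q\cdot(w\cdot w').\label{wwq}
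\end{align}
The same identities hold with $U$ in place of $W$.

\begin{lemma}\label{squares}
If $x\in W$ or $x\in U$, and $x\cdot x\in Q\oplus K$, then $x\cdot x\in K$.
\end{lemma}

\begin{proof}
By symmetry we need only treat $W$. As $[W,W]\subset\liez$, the expressions $w\cdot w'$ and $L(w)L(w')$ define linear maps $\mu:S^2W\to\liep/K$ and $L:S^2W\to\operatorname{End}(\lieg)$. The space $B=\mu^{-1}((Q\oplus K)/K)$ has codimension at most $\dim X_0<m$. For $p\in B$ we regard $\mu(p)$ as an element of $Q$, and we write $\bar p\in W^2$ for the polynomial defined by $p$. We claim that $\mu$ vanishes on $B$.

The product $w_1\cdot(w_2\cdot(w_3\cdot w_4))$ is symmetric in its four arguments. Hence $L(p)\mu(p')=L(p')\mu(p)$ for $p,p'\in B$, by \eqref{K}. By \eqref{wwq},
\[ L(p)\mu(p')=\tfrac13\,\bar p\,\mu(p')+\mu(p')\cdot\mu(p). \]
The last term is symmetric in $p,p'$, since $[Q,Q]=0$. So in the polynomial ring we have
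\[ \bar p\,\mu(p')=\bar p'\mu(p)\qquad(p,p'\in B). \]
The image $\bar B$ of $B$ in $W^2$ has dimension greater than $3(2m-1)-m\ge2(2m-1)$. In particular it is non-zero, so there is a rational function $f$ with $\mu(p)=f\bar p$ for all $p\in B$. We can write $f=f_1b_1+f_2b_2$ with $f_1,f_2\in\C(\tau,a_1,a_2)$. Each $f_j\bar B$ lies in $\langle\tau^ia_1,\tau^ia_2:0\le i\le2m-2\rangle$, which has dimension $2(2m-1)$. So $f_1=f_2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nolsa}]
The condition $w\cdot w\in Q\oplus K$ consists of fewer than $m$ homogeneous equations on the $2m$-dimensional space $W$. So it has a solution $w\neq0$. For this $w$, the conditions $u\cdot u\in Q\oplus K$ and $w\cdot u\in Q\oplus K$ consist of fewer than $2m$ homogeneous equations on $U$. So they have a solution $u\neq0$. By Lemma~\ref{squares}, $w\cdot w$ and $u\cdot u$ lie in $K$.

Put $q=wu\neq0$, and let $q'\in Q$ satisfy $w\cdot u\equiv q'$ modulo $K$. Then $u\cdot w\equiv q'-q$. By \eqref{K} and \eqref{wwq},
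\[ w\cdot\bigl(w\cdot(u\cdot w)\bigr)=\tfrac13w^2(q'-q). \]
On the other hand, $w\cdot(u\cdot w)=u\cdot(w\cdot w)+q\cdot w$. So \eqref{K} and \eqref{wqw} give
\[ w\cdot\bigl(w\cdot(u\cdot w)\bigr)=w\cdot(q\cdot w)=-\tfrac13w^2q. \]
Hence $w^2q'=0$, so $q'=0$ and $w\cdot u\in K$. Exchanging $w$ and $u$, and replacing $q$ by $-q$, the same computation gives $u\cdot w\in K$. Then $[w,u]\in K$, contradicting $q\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $m$ and $t$, and choose $D$ and $\dim X$ such that $\dim\lieg=n$. The construction provides a rational form $\lieg_\Q$ of $\lieg$. Let $G$ be the connected and simply connected Lie group with Lie algebra $\lieg_\Q\otimes\R$. By Proposition~\ref{lie} it is metabelian of class $4$. A left-invariant affine structure on $G$ would give a left-symmetric structure on $\lieg$ by complexification. By Theorem~\ref{bdd}, so would a simply transitive affine action. Both are excluded by Theorem~\ref{nolsa}.
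\end{proof}

\begin{remark}
The tensors $T_\kappa$ and $\omega$ are generic rather than explicit, and the resulting dimensions are very large. We have not tried to find the smallest dimension of a counterexample of class $4$.
\end{remark}

\section{Lattices and finite $p$-groups}

So far we have dealt with connected groups. Milnor \cite{Mi} also asked whether every torsion-free virtually polycyclic group is the fundamental group of a compact complete affinely flat manifold. Since our examples are rational, they apply to this question as well.

\begin{corollary}
There is a finitely generated torsion-free metabelian group of nilpotency class $4$ which has no free, properly discontinuous and cocompact affine action on any $\R^k$.
\end{corollary}

\begin{proof}
By Malcev's criterion, the group $G$ of Theorem~\ref{main} has a lattice $\Gamma$, and $\Gamma$ is metabelian of class $4$. By a theorem of Fried, Goldman and Hirsch \cite{FGH}, a nilpotent subgroup of $\Aff(\R^k)$ acting freely, properly discontinuously and cocompactly is a lattice in a connected nilpotent subgroup which acts simply transitively. For $\Gamma$, this subgroup would be isomorphic to $G$ by Malcev rigidity, contradicting Theorem~\ref{main}.
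\end{proof}

The finite counterpart of a simply transitive affine group is a regular subgroup of $A\rtimes\operatorname{Aut}(A)$ with $A$ a finite abelian group. Such a subgroup is the multiplicative group of a left brace with additive group $A$. D.~Bachiller \cite{Ba} used a filiform example of Burde to obtain $p$-groups of class $9$ which do not arise in this way. His argument applies to our Lie algebras.

\begin{corollary}
For every sufficiently large prime $p$ there is a finite metabelian $p$-group of class $4$ and exponent $p$ which is not the multiplicative group of a left brace.
\end{corollary}

\begin{proof}
Let $n=\dim\lieg$. Choose a basis of $\lieg_\Q$ with integral structure constants, and let $\lieg_p$ be the reduction modulo $p$. Left-symmetric structures are the solutions of a system of polynomial equations with integer coefficients. By Theorem~\ref{nolsa} and the Nullstellensatz, this system has no solution over $\F_p$ for large $p$. For large $p$, the group $G_p$ attached to $\lieg_p$ by the Lazard correspondence is metabelian of class $4$, exponent $p$ and order $p^n$.

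Suppose that $G_p$ is the multiplicative group of a left brace. In a left brace of order $p^n$ with $p\ge n+2$, every element has the same additive and multiplicative order \cite{Ba}. So $G_p$ is a regular subgroup of $\Aff(\F_p^n)\subset{\rm GL}_{n+1}(\F_p)$, and it consists of unipotent matrices. As $p>n+1$, the logarithm gives a Lie algebra homomorphism $\lieg_p\to\F_p^n\rtimes\mathfrak{gl}_n(\F_p)$.

Its translational part is injective, since an element of the kernel exponentiates to a map fixing the origin. It is therefore a bijective cocycle, and $\lieg_p$ has a left-symmetric structure. This is a contradiction.
\end{proof}

\end{document}
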